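\documentclass[12pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ZT}{\bZ[T]}
\newcommand{\hw}{\widehat{\omega}}
\newcommand{\et}{\quad\mbox{and}\quad}

\begin{document}

\title{Gel'fond's criterion in bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the uniform exponent of polynomial approximation in
degree $n$ of a transcendental real number is at most $2n-cn^{3/4}$.
We also lower the factor $2$ in the bound of Davenport and Schmidt for
uniform approximation by algebraic numbers, for $S$-numbers, and for
every transcendental real number in most degrees.
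\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

By Gel'fond's criterion, integer polynomials cannot take very small
values at a transcendental number at every scale. In bounded degree,
this is measured by an exponent. Let $\xi$ be a transcendental real
number and let $n$ be a positive integer. We denote by
$\hw_n=\hw_n(\xi)$ the supremum of all $\omega$ such that the conditions
\[
 \deg(P)\le n,\quad \|P\|\le H \et |P(\xi)|\le H^{-\omega}
\]
have a non-zero solution $P\in\ZT$ for each sufficiently large $H$,
where $\|P\|$ is the largest absolute value of the coefficients of $P$.
Asking only for arbitrarily large $H$ defines Mahler's exponent
$\omega_n$. Similarly, $\hw_n^*$ is the supremum of all $\omega$ such
that, for each sufficiently large $H$, some algebraic number $\alpha$ of
degree at most $n$ and naive height $H(\alpha)\le H$ satisfies
$|\xi-\alpha|\le H(\alpha)^{-1}H^{-\omega}$. Upper bounds for such
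exponents are closely tied to Wirsing's problem, as explained in the
survey \cite{Bu2}.

The box principle gives $\hw_n\ge n$, and the theorem of Davenport and
Schmidt \cite[Theorem 2b]{DS} gives
\begin{equation}
 \label{eq:DS}
 \hw_n^*\le \hw_n\le 2n-1.
\end{equation}
For large $n$, the last bound was lowered to $2n-3/2+o(1)$ by Bugeaud
and Schleischitz \cite{BS}, and then to $2n-2+o(1)$ by Schleischitz
\cite{Sc}. The best previous estimate known to us, for either exponent,
is that of Po\"els \cite{Po}, namely $2n-(1/3)n^{1/3}$ for all large
$n$. He raises there the possibility of replacing $n^{1/3}$ by
$n^{1/2}$. All these bounds leave open the question whether the factor
$2$ in \eqref{eq:DS} is asymptotically attained. Our results on these two
questions are collected in the following statement.

\begin{theorem}
 \label{thm:main}
There is an absolute constant $c>0$ such that each transcendental real
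number $\xi$ has the following five properties.
\begin{enumerate}
\item[1)] For every $n\ge1$, we have $\hw_n\le 2n-cn^{3/4}$.
\item[2)] For every $n\ge1$, we have $\hw_n^*\le 1.96\,n$.
\item[3)] For infinitely many $n$, we have $\hw_n\le 1.96\,n$.
\item[4)] For every $\epsilon>0$ and every $N\ge1$, at most $\epsilon N$
positive integers $n\le N$ satisfy $\hw_n>(2-c\epsilon)n$.
\item[5)] If $t\ge1$ and $\omega_k\le tk$ for $k=1,\dots,n$, then
$\hw_n\le(2-c/\sqrt{t}\,)n$.
\end{enumerate}
\end{theorem}

Statement 1) is the main result. It establishes the estimate suggested by
Po\"els and goes beyond it. By 2), the factor $2$ is not optimal for
$\hw_n^*$. By 3) and 4), there is no real number for which $\hw_n/n$
tends to $2$, even along a set of integers of positive upper density.
Statement 5) gives $\limsup\hw_n/n<2$ for each $S$-number in Mahler's
classification. We do not obtain a bound $\hw_n\le(2-c)n$ valid for all
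$\xi$ and all $n$ at once, and we indicate in \S\ref{sec:end} what is
missing. The proof allows $c=10^{-16}$. We have not tried to optimize
this value, so 1) improves on \cite{Po} only for very large $n$.

To describe the tools, let $h(P)$ denote the logarithm of the Mahler
measure of a non-zero polynomial $P\in\ZT$, which we call its
\emph{height}, and put
\[
 v(P)=h(P)-\log|P(\xi)|.
\]
The first tool, proved in \S\ref{sec:count}, says that $v$ cannot be
both large and regular. The reason is that small values of many
different sizes generate, by sums and products, more numbers than there
are polynomials to represent them. The two-sided hypothesis is of the
kind found in Nesterenko's criterion \cite{Ne} and in the criteria for
algebraic independence derived from it in \cite{Ch}.

\begin{theorem}
 \label{thm:count}
Let $n$ be a positive integer and let $0<\kappa_1\le\kappa_2$. Suppose
that, for each sufficiently large real number $y$, there is a non-zero
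$P\in\ZT$ with $\deg(P)\le n$, $h(P)\le y$ and
$\kappa_1y\le v(P)\le\kappa_2y$. Then, for each integer $m\ge1$, we have
\[
 \kappa_2\le (n+2m)\Big(1+\frac{\kappa_2-\kappa_1}{m}\Big).
\]
\end{theorem}

Statements 2) and 3) are deduced from this in \S\ref{sec:basic}.
Statements 4) and 5) are proved in \S\ref{sec:jump}, where we analyze the
possible irregularities of $v$. The proof of 1) requires in addition a
finer count, made in \S\ref{sec:next}, and the following result from
\S\ref{sec:thue}. Here the height of an algebraic number is that of its
minimal polynomial in $\ZT$.

\begin{theorem}
 \label{thm:thue}
Let $\alpha$, $\beta$, $\beta'$ be complex algebraic numbers of
respective degrees $d$, $f$, $f'$ and heights $b$, $\ell$, $\ell'$, with
$|\alpha|\le\rho$. Suppose that
\[
 \max\Big\{f',\,\frac{b}{\ell}\Big\}\le\frac{d}{2000f}
 \et
 \ell'\ge\frac{d\ell}{20f}.
\]
If $\ell$ is sufficiently large in terms of $d$ and $\rho$ only, the
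inequalities $|\alpha-\beta|\le e^{-d\ell/2}$ and
$|\alpha-\beta'|\le e^{-d\ell'/2}$ cannot both hold.
\end{theorem}

This is a form of the Thue--Siegel principle, by which one very good
approximation to an algebraic number rules out all later ones (see
Bombieri \cite{Bo} and Bombieri and Mueller \cite{BM}). We need it when
the absolute Weil height $\ell/f$ of $\beta$ exceeds that of $\alpha$ by
no more than a constant factor, and so we give a proof suited to this
range.

\medskip\noindent\textbf{Sketch of proof of 1):}
Suppose that $\hw_n>2n-\Delta$ with $\Delta$ small compared to $n^{3/4}$.
Consider the irreducible polynomials $Q_1,Q_2,\dots$ of degree at most
$n$ which set the successive records for $v$. By Theorem \ref{thm:count},
the ratio $h(Q_{i+1})/h(Q_i)$ exceeds a fixed constant greater than $1$
infinitely often. During such a jump, the polynomials provided by the
definition of $\hw_n$ are multiples of $Q_i$. Comparing resultants, we
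find that the cofactor is essentially a power of one irreducible
polynomial $E$, whose degree $f$ is at most a constant times $\Delta^2/n$
and for which $v(E)$ is close to $nh(E)$. A second count, which uses the
powers of $E$, shows that there is a later jump starting below a constant
times $\Delta h(E)/f$. It comes with polynomials $Q_{i'}$ and $E'$. The
roots of $Q_{i'}$, $E$ and $E'$ nearest to $\xi$ then contradict Theorem
\ref{thm:thue}, because $\deg(E)\deg(E')$ is small compared to $n$.

\section{Notation and preliminaries}
\label{sec:prelim}

The transcendental real number $\xi$ is fixed throughout. Unless
otherwise stated, polynomials belong to $\ZT$, and the constants implied
by $O$ and $\ll$ depend only on $\xi$ and on the bounds imposed on the
degrees. By an \emph{irreducible} polynomial we mean a non-constant
irreducible element of $\ZT$ with positive leading coefficient.

The functions $h$ and $v$ are additive, in the sense that
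$h(PQ)=h(P)+h(Q)$ and $v(PQ)=v(P)+v(Q)$. We have $h\ge0$, and $v$
vanishes on constants. Moreover $h(P)=\log\|P\|+O(1)$, so that only
finitely many polynomials have bounded degree and height. If
$0<\omega<\hw_n$, then for each large $y$ there is a non-zero $P$ with
\begin{equation}
 \label{eq:unif}
 \deg(P)\le n,\quad h(P)\le y \et v(P)\ge\omega y.
\end{equation}

We will use the standard linearization argument (see
\cite[Lemma 2.1]{Ro}) in the following form. Let $\phi=v-a_1h-a_2\deg$
with $a_1,a_2\ge0$. This function is additive and is at most $0$ on
constants. Thus any $P$ with $\phi(P)>0$ has an irreducible factor $F$
with $\phi(F)\ge\phi(P)/\deg(P)$. In particular, if $\phi$ is not bounded
above on the polynomials of degree at most $k$, then $\phi(F)\ge0$ for
irreducible $F$ of degree at most $k$ and arbitrarily large height.

\begin{lemma}
 \label{lem:res}
{\rm a)} If $F$ and $G$ are non-zero and coprime in $\bQ[T]$, then
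\[
 \min\{v(F),v(G)\}\le\deg(F)h(G)+\deg(G)h(F)+O(1).
\]
{\rm b)} Suppose that $Q$ is irreducible, that it does not divide $P$,
and that $v(F)\le v(Q)$ for each irreducible factor $F$ of $P$. Then
\[
 v(P)\le\deg(P)h(Q)+\deg(Q)h(P)+O(1).
\]
\end{lemma}

\begin{proof}
Part a) is clear if $F$ or $G$ is constant. Otherwise it is the classical
estimate for the resultant
\[
 1\le|\mathrm{Res}(F,G)|\ll\|F\|^{\deg(G)}\|G\|^{\deg(F)}
 \max\Big\{\frac{|F(\xi)|}{\|F\|},\frac{|G(\xi)|}{\|G\|}\Big\}
\]
from \cite[\S5]{DS} (see \cite[Proposition 3.1]{Ro} for a more general
form). For b), apply a) to $Q$ and each irreducible factor of $P$, and
add the results.
\end{proof}

\begin{lemma}
 \label{lem:root}
Each irreducible polynomial $P$ has a root $\alpha$ with
\[
 -\log|\xi-\alpha|\ge v(P)-\deg(P)h(P)-O(1).
\]
\end{lemma}

\begin{proof}
Let $d=\deg(P)$ and let $\alpha$ be a root nearest to $\xi$. Then
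$|P(\xi)|\ge 2^{1-d}|P'(\alpha)|\,|\xi-\alpha|$. If $d=1$, we have
$|P'(\alpha)|\ge1$. If $d\ge2$, we have $|P'(\alpha)|\gg e^{-(d-2)h(P)}$
because the discriminant of $P$ is a non-zero integer (compare
\cite[Lemma A.8]{Bu1}).
\end{proof}

The next lemma is a slightly weakened form of a result of Bugeaud and
Schleischitz \cite{BS}.

\begin{lemma}
 \label{lem:BS}
If $\omega_k>n+k$, then $\hw_n\le n+k$.
\end{lemma}

\begin{proof}
By linearization, there are irreducible polynomials $E$ of degree at most
$k$ and arbitrarily large height $\ell$ with $v(E)\ge(n+k+1)\ell$. A
non-zero $P$ with $\deg(P)\le n$ and $h(P)\le\ell-1$ is coprime to $E$,
so Lemma \ref{lem:res} a) gives $v(P)\le(n+k)\ell+O(1)$. It remains to
compare this with \eqref{eq:unif} for $y=\ell-1$.
\end{proof}

\section{Estimates for a regular family of small values}
\label{sec:count}

The goal of this section is to prove Theorem \ref{thm:count}. We first
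show that, at infinitely many scales, the values at $\xi$ of the
polynomials of a given degree are rather dense. The argument is a
variant of those of Wirsing \cite{Wi} and Davenport and Schmidt
\cite{DS}.

\begin{lemma}
 \label{lem:cover}
Let $m\ge1$ be an integer. There are arbitrarily large real numbers $b$
such that, for each real $x$, some $A\in\ZT$ satisfies
\[
 \deg(A)<2m,\quad \|A\|\ll|x|+e^b \et |A(\xi)-x|\ll e^{b-mb}.
\]
\end{lemma}

\begin{proof}
For each $X\ge1$, the box principle gives a non-zero $G$ with
\begin{equation}
 \label{eq:box}
 \deg(G)\le m,\quad \|G\|\le X \et |G(\xi)|\ll X^{-m}.
\end{equation}
It satisfies $v(G)-mh(G)\ge\log X-O(1)$. By linearization, there are
therefore irreducible polynomials $F$ of degree at most $m$ and
arbitrarily large height $b$ with $v(F)\ge mb$, that is
$|F(\xi)|\le e^{b-mb}$. Given such an $F$, choose $G$ as in
\eqref{eq:box} with $X$ a small constant multiple of $e^b$, so that
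$h(G)<b$. Then $F$ and $G$ are coprime.

Any real polynomial of degree less than $2m$ can be written as $UF+WG$
with $\deg(W)<\deg(F)$, and then both terms have degree less than $2m$.
So the space of these polynomials has a basis made of products $T^jF$
and $T^jG$. Each element of this basis has norm $O(e^b)$ and takes a
value $O(e^{b-mb})$ at $\xi$. We obtain $A$ by expanding the constant
polynomial $x$ in this basis and rounding each coordinate to a nearest
integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Fix an integer $r\ge1$, on which the implied constants may depend. Choose
a large $b$ as in Lemma \ref{lem:cover}, and define $Y$ by
\[
 mb=(\kappa_2-\kappa_1+\kappa_2/r)Y.
\]
Put $G_0=1$ and, for $s=1,\dots,r$, let $G_s$ be a polynomial given by
the hypothesis for $y=sY/r$. Write $v_s=v(G_s)$. Then we have
\[
 v_0=0,\quad v_r\ge\kappa_1Y \et v_{s+1}\le v_s+mb\quad(0\le s<r).
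\]
Multiplying each $G_s$ by a positive integer, which does not change
$v_s$, we may assume that $Y-\log2\le h(G_s)\le Y$. Then $|G_s(\xi)|$ is
within a factor $2$ of $e^{Y-v_s}$.

Let $x_0$ be a real number with $|x_0|\le e^{Y+b}$. Suppose that, for
some $s\le r$, we have defined $x_s$ with $|x_s|\ll e^{Y+b-v_s}$. Lemma
\ref{lem:cover} applied to $x_s/G_s(\xi)$ gives a polynomial $A_s$ with
$\deg(A_s)<2m$ and $\|A_s\|\ll e^b$ such that
\[
 x_{s+1}:=x_s-G_s(\xi)A_s(\xi)
 \quad\text{satisfies}\quad |x_{s+1}|\ll e^{Y+b-v_s-mb}.
\]
If $s<r$, this is $O(e^{Y+b-v_{s+1}})$ and we can continue. At the end,
$x_0$ lies within $O(e^{Y+b-v_r-mb})$ of the value at $\xi$ of
$G_0A_0+\cdots+G_rA_r$. This polynomial has degree less than $n+2m$ and
norm $O(e^{Y+b})$, and there are $O(e^{(n+2m)(Y+b)})$ such polynomials.
As $x_0$ is any point of an interval of length $2e^{Y+b}$, we conclude
that
\[
 \kappa_2Y\le v_r+mb\le(n+2m)(Y+b)+O(1).
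\]
The result follows upon dividing by $Y$ and letting first $b$ and then
$r$ tend to infinity.
\end{proof}

\begin{corollary}
 \label{cor:count}
If $n\ge26$, the hypothesis of Theorem \ref{thm:count} does not hold with
$\kappa_1=1.96\,n$ and $\kappa_2=2.042\,n$.
\end{corollary}

\begin{proof}
Take $m=\lceil0.15\,n\rceil$, so that $x=2m/n$ lies in $[0.3,0.5]$. The
theorem would give $2.042\le(1+x)(1+0.164/x)$. However, the right hand
side is a convex function of $x$ which is less than $2.02$ at both ends
of the interval.
\end{proof}

\section{Basic estimates for the uniform exponents}
\label{sec:basic}

For a given $n$, we define a sequence $(Q_i)_{i\ge1}$ of irreducible
polynomials of degree at most $n$, and write $h_i=h(Q_i)$. Among those of
height $0$, we choose $Q_1$ with $v(Q_1)$ maximal. Given $Q_i$, we let
$h_{i+1}$ be the least height of an irreducible $F$ of degree at most $n$
with $v(F)>v(Q_i)$, and we choose $Q_{i+1}$ of that height with
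$v(Q_{i+1})$ maximal. Such an $F$ exists by the proof of Lemma
\ref{lem:cover}. The sequences $(h_i)$ and $(v(Q_i))$ are strictly
increasing and unbounded. By construction, each irreducible $F$ satisfies
\begin{equation}
 \label{eq:record}
 v(F)\le v(Q_i)\quad\text{if}\quad\deg(F)\le n\et h(F)<h_{i+1}.
\end{equation}
Applying Lemma \ref{lem:res} b) with $Q=Q_{i+1}$, we deduce that any
non-zero $P$ with $\deg(P)\le n$ and $h(P)<h_{i+1}$ satisfies
\begin{equation}
 \label{eq:upper}
 v(P)\le nh_{i+1}+\deg(Q_{i+1})h(P)+O(1).
\end{equation}
In particular, we have
\begin{equation}
 \label{eq:vQ}
 v(Q_i)\le n(h_i+h_{i+1})+O(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}, part 2)]
For $n\le25$, this follows from \eqref{eq:DS}. Suppose that $n\ge26$ and
$\hw_n^*>1.96\,n$. The minimal polynomial $P$ of an algebraic number
$\alpha$ near $\xi$ satisfies $|P(\xi)|\ll\|P\|\,|\xi-\alpha|$. Thus, for
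each large $y$, the conditions \eqref{eq:unif} with $\omega=1.96\,n$ have
an irreducible solution. By \eqref{eq:record}, this gives
$v(Q_i)\ge1.96\,nh_{i+1}$ for all large $i$. Using \eqref{eq:vQ} twice,
we get $h_{i+1}\le h_i/0.96+O(1)$ and then $v(Q_i)\le2.042\,nh_i$ for
large $i$. Hence, for each large $y$, the index $i$ with
$h_i\le y<h_{i+1}$ satisfies $1.96\,ny\le v(Q_i)\le2.042\,ny$, against
Corollary \ref{cor:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part 3)]
Suppose first that $\omega_k\ge2.0419\,k$ for infinitely many $k$. For
such $k$, Lemma \ref{lem:BS} applies with $n=\lceil1.0419\,k\rceil-1$ and
gives $\hw_n\le n+k$. This is at most $1.96\,n$ when $k$ is large.

Otherwise, we have $\omega_n+1<2.042\,n$ for all large $n$. For such an
$n$ and each large $y$, any non-zero $P$ with $\deg(P)\le n$ and
$h(P)\le y$ satisfies $v(P)\le2.042\,ny$. In view of \eqref{eq:unif},
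Corollary \ref{cor:count} then gives $\hw_n\le1.96\,n$.
\end{proof}

\section{Estimates for a jump}
\label{sec:jump}

In this section and the next, $n$ and $\Delta$ are positive integers, we
put $\delta=1/3000$ and $D=10^8\Delta$, and we assume that
\begin{equation}
 \label{eq:hyp}
 \hw_n>2n-\Delta \et D\le10^{-7}n.
\end{equation}
For each large $y$, we choose a non-zero polynomial $P_y$ with
\[
 \deg(P_y)\le n,\quad h(P_y)\le y \et v(P_y)\ge(2n-\Delta)y.
\]
We say that an index $i$ is a \emph{jump} if $h_i\le(1-\delta)h_{i+1}$.
The main result of this section is the following.

\begin{proposition}
 \label{prop:jump}
There are infinitely many jumps. For each sufficiently large jump $i$, we
have
\begin{equation}
 \label{eq:jumpQ}
 \deg(Q_i)\ge n-\Delta \et v(Q_i)\ge nh_i+(n-D)h_{i+1},
\end{equation}
and there is an irreducible polynomial $E$ whose degree $f$ and height
$\ell$ satisfy
\begin{equation}
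 \label{eq:jumpE}
 |v(E)-n\ell|\le D\ell,\quad
 \frac{fh_{i+1}}{D}\le\ell\le\frac{Dh_{i+1}}{n} \et f\le\frac{D^2}{n}.
\end{equation}
\end{proposition}

The fact that good approximations have an irreducible factor of degree
close to $n$, when $\hw_n$ is close to $2n$, was shown by Po\"els
\cite[\S5]{Po}. What we add is a description of the cofactor. We start
with the indices which are not jumps.

\begin{lemma}
 \label{lem:nojump}
For each large $i$, we have $\deg(Q_i)\ge n-\Delta$. If moreover $i$ is
not a jump, then for $h_i\le y<h_{i+1}$ we have
\begin{equation}
 \label{eq:regular}
 (2-\delta)ny\le v(P_y)\le(2+2\delta)ny.
\end{equation}
\end{lemma}

\begin{proof}
Applying \eqref{eq:upper} to $P_y$ with $y=h_{i+1}-1$, we obtain
$(2n-\Delta)h_{i+1}\le(n+\deg(Q_{i+1}))h_{i+1}+O(1)$. This proves the
first assertion, since $\Delta$ is an integer. The lower bound in
\eqref{eq:regular} holds because $\Delta\le\delta n$. The upper bound
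follows from \eqref{eq:upper}, because $h_{i+1}\le y/(1-\delta)$ and
$1/(1-\delta)<1+2\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jump}]
If there were only finitely many jumps, \eqref{eq:regular} would hold for
all large $y$. Theorem \ref{thm:count} with $m=\lceil n/10\rceil$ would
then give $2n\le1.01(1.2\,n+2)$, which is false since $n\ge10^{15}$.

Fix a large jump $i$, and put $Q=Q_i$, $H=h_{i+1}$ and $B=H-h_i$, so that
$B\ge\delta H$. Let $I$ denote the interval $[h_i+B/3,H)$. We claim that
$Q$ divides $P_y$ for each $y\in I$. Otherwise, \eqref{eq:record} and
Lemma \ref{lem:res} b) would give $(2n-\Delta)y\le nh_i+ny+O(1)$. This
implies $n\delta H/3\le\Delta H+O(1)$, against \eqref{eq:hyp}. So we can
write $P_y=QR_y$. By Lemma \ref{lem:nojump} and \eqref{eq:vQ}, the
cofactor satisfies $\deg(R_y)\le\Delta$, $h(R_y)\le y-h_i$ and
\begin{equation}
 \label{eq:Rlow}
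 v(R_y)\ge nB-2n(H-y)-\Delta H-O(1).
\end{equation}
On the other hand, a non-zero $F$ with $\deg(F)\le\Delta$ and $h(F)<H$ is
not divisible by $Q$. So \eqref{eq:record} and Lemma \ref{lem:res} b)
give
\begin{equation}
 \label{eq:Rup}
 v(F)\le\deg(F)h_i+nh(F)+O(1).
\end{equation}
For $R=R_{H-1}$, this yields $v(R)\le\Delta H+nB+O(1)$. Therefore
\[
 v(Q)=v(P_{H-1})-v(R)\ge nh_i+(n-2\Delta)H-O(1),
\]
and \eqref{eq:jumpQ} is proved.

We now construct $E$. Consider the function
$\phi=v-(n-3\Delta/\delta)h-H\deg$. By \eqref{eq:Rlow}, we have
\[
 \phi(R)\ge 3\Delta B/\delta-2\Delta H-O(1)\ge\Delta H-O(1)>0.
\]
So $R$ has an irreducible factor $E$ with $\phi(E)\ge0$. Let $f\le\Delta$
be its degree and $\ell\le H$ its height. Together with \eqref{eq:Rup},
we get
\begin{equation}
 \label{eq:vE}
 fH+(n-3\Delta/\delta)\ell\le v(E)\le fh_i+n\ell+O(1).
\end{equation}
Thus $f\delta H\le fB\le3\Delta\ell/\delta+O(1)$. In particular $\ell$
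tends to infinity with $i$ and, as $3/\delta^2<10^8/2$, we find
$fH\le D\ell/2$. Then \eqref{eq:vE} gives $|v(E)-n\ell|\le D\ell$.

It remains to show that $\ell\le DH/n$, since this implies
$f\le D\ell/H\le D^2/n$. For $y\in I$, write $R_y=E^{j(y)}S_y$ where $E$
does not divide $S_y$. Lemma \ref{lem:res} a) gives
\[
 \min\{v(S_y),v(E)\}\le fH+\Delta\ell+O(1).
\]
The right hand side is at most $D\ell$, which is less than $v(E)$. Hence
$v(S_y)\le2\Delta H+O(1)$. As $fj(y)\le\Delta$, we also deduce from
\eqref{eq:vE} that $j(y)v(E)\le nj(y)\ell+\Delta H+O(1)$. Comparing with
\eqref{eq:Rlow}, we obtain
\begin{equation}
 \label{eq:stair}
 B-j(y)\ell\le2(H-y)+4\Delta H/n+O(1)\qquad(y\in I).
\end{equation}
Put $j_0=j(H-1)$ and $s=B-j_0\ell$. We have $s\ge1$ because
$j_0\ell\le h(R)\le B-1$, and \eqref{eq:stair} gives
$s\le4\Delta H/n+O(1)$. So the point $y=H-s-1$ belongs to $I$. It
satisfies $j(y)\ell\le y-h_i=j_0\ell-1$, and thus $j(y)\le j_0-1$. At
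this point, \eqref{eq:stair} gives $s+\ell\le2s+4\Delta H/n+O(1)$. We
conclude that $\ell\le8\Delta H/n+O(1)\le DH/n$.
\end{proof}

Infinitely many of the polynomials $E$ have the same degree. Since
$|E(\xi)|\le e^{-(n-D-1)\ell}$, we obtain the following consequence.

\begin{corollary}
 \label{cor:jump}
There is a positive integer $f\le D^2/n$ with $\omega_f\ge n-D-1$.
\end{corollary}

From now on, we take $c=10^{-16}$. Suppose that $\hw_n>2n-x$ for a real
number $x\le cn$. Then $x>1$ by \eqref{eq:DS}, and so
\begin{equation}
 \label{eq:choice}
 \text{\eqref{eq:hyp} holds for $\Delta=\lceil x\rceil$, with
 $D\le2\cdot10^8x$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}, parts 4) and 5)]
For 4), we may assume that $\epsilon<1$. Call a positive integer $m$ bad
if $\hw_m>(2-c\epsilon)m$, and let $n$ be the largest bad integer with
$n\le N$, if there is one. Apply \eqref{eq:choice} with $x=c\epsilon n$,
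and let $f\le D$ be given by Corollary \ref{cor:jump}. If
$2D<m\le n-3D$, then $\omega_f>m+f$, so Lemma \ref{lem:BS} gives
$\hw_m\le m+D<3m/2$ and $m$ is not bad. Hence there are at most
$5D\le\epsilon N$ bad integers up to $N$.

If 5) fails, we apply \eqref{eq:choice} with $x=cn/\sqrt{t}$. Corollary
\ref{cor:jump} gives $n/2\le\omega_f\le tf\le tD^2/n\le4\cdot10^{-16}n$,
which is impossible.
\end{proof}

\section{Estimates for a later jump}
\label{sec:next}

We keep the hypotheses and notation of \S\ref{sec:jump}. We show here
that each jump forces another one at a controlled height.

\begin{proposition}
 \label{prop:next}
Let $E$ be an irreducible polynomial of degree $f\le D$ and height $\ell$
with $|v(E)-n\ell|\le D\ell$. If $\ell$ is sufficiently large, there is a
jump $i'$ with
\[
 h_{i'}\le2000D\ell/f \et h_{i'+1}\ge500D\ell/f.
\]
\end{proposition}

The proof is again a count of values. This time Lemma \ref{lem:cover} is
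not available, as we cannot choose the scale. We use instead the residue
classes modulo $E$.

\begin{lemma}
 \label{lem:blocks}
Let $N$ and $r$ be positive integers, let $Y>0$, and let $E$ be an
irreducible polynomial of degree $f$ and height $\ell$. For
$\nu=1,\dots,r$, let $G_\nu$ be a non-zero polynomial, let $a_\nu\ge f$
be an integer, and put $\lambda_\nu=f(Y-h(G_\nu))+a_\nu\ell$. Suppose
that, for each $\nu$,
\[
 \deg(G_\nu)+a_\nu\le N,\quad h(G_\nu)\le Y-\ell \et
 \lambda_\nu\le v(E)-\ell,
\]
and that $v(G_{\nu+1})\ge v(G_\nu)+v(E)$ for $\nu<r$. If $\ell$ is
sufficiently large in terms of $\xi$, $N$ and $r$, then
\[
 \sum_{\nu=1}^r(\lambda_\nu-f\ell)\le(N+1)Y+O(1),
\]
where the implied constant depends only on $\xi$, $N$ and $r$.
\end{lemma}

\begin{proof}
Fix $\nu$, and put $a=a_\nu$ and $y=Y-h(G_\nu)\ge\ell$. There are at
least $e^{(a+1)y}$ polynomials of degree at most $a$ and norm at most
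$e^y$. If two of them are congruent modulo $E$, their difference is $EC$
for some $C\in\ZT$ with $\deg(C)\le a-f$ and $\|C\|\ll e^{y-\ell}$. So
each class contains $O(e^{(a-f+1)(y-\ell)})$ of them, and we can select a
set $\cA_\nu$ of pairwise incongruent ones with
\[
 \log|\cA_\nu|\ge fy+(a-f+1)\ell-O(1)\ge\lambda_\nu-f\ell-O(1).
\]

Let $A$ be the difference of two distinct elements of $\cA_\nu$. It is
coprime to $E$, and $h(A)\le y+O(1)$. Since $\lambda_\nu\le v(E)-\ell$,
Lemma \ref{lem:res} a) gives $v(A)\le fh(A)+a\ell+O(1)$. Hence
\[
 -\log|A(\xi)|\le(f-1)h(A)+a\ell+O(1)\le\lambda_\nu-y+O(1).
\]
As $|A(\xi)|\ll e^y$ and $|G_\nu(\xi)|=e^{Y-y-v(G_\nu)}$, we obtain
\[
 e^{Y-v(G_\nu)-\lambda_\nu}\ll|G_\nu(\xi)A(\xi)|\ll e^{Y-v(G_\nu)}.
\]
By hypothesis, the upper bound for any later index is at most $e^{-\ell}$
times the lower bound for the index $\nu$. Looking at the first index
where two choices differ, we deduce that the sums
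$G_1A_1+\cdots+G_rA_r$ with $A_\nu\in\cA_\nu$ take distinct values at
$\xi$. These sums have degree at most $N$ and norm $O(e^Y)$. Therefore
$|\cA_1|\cdots|\cA_r|\ll e^{(N+1)Y}$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:next}]
Define
\[
 p=\lceil D/f\rceil,\quad j=1000p,\quad u=jf \et Y=j\ell,
\]
so that $1000D\le u\le2000D$ and $Y=u\ell/f$. For $t=51,\dots,98$, put
$y_t=tY/100$. If some $y_t$ lies in $[h_{i'},h_{i'+1})$ for a jump $i'$,
this jump has the required properties. Assume on the contrary that there
is no such $t$. Then \eqref{eq:regular} holds at each $y_t$.

We apply Lemma \ref{lem:blocks} with $N=n+u$ to the following pairs
$(G,a)$, whose number is bounded in terms of $n$. We first take
\[
 G=E^s,\quad a=n-D-1-(j-s)f\qquad(0\le s<j).
\]
Then we take, in the lexicographic order on $(t,s)$,
\[
 G=P_{y_t}E^s,\quad a=u-sf\qquad(51\le t\le98,\ 0\le s<19p).
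\]

In both families, we have $a\ge f$ and $\deg(G)+a\le n+u$. We also have
$h(G)\le Y-\ell$, because $y_t+s\ell\le999p\ell$ in the second family.
The number $\lambda$ attached to a pair of the first family is
$(n-D-1)\ell$. For a pair of the second family, it satisfies
\[
 (2000p-10tp-2s)f\ell\le\lambda\le2u\ell\le(n-D-1)\ell.
\]
So $\lambda\le v(E)-\ell$ in all cases.

We next check that $v(G)$ increases by at least $v(E)$ from each pair to
the following one. This is clear when only $s$ changes. Note that
$v(E)\le(1+\delta)n\ell$. Between the two families, \eqref{eq:regular}
gives
\[
 v(P_{y_{51}})\ge0.51(2-\delta)nY\ge(1+\delta)nY\ge jv(E).
\]
For $51\le t\le97$, it gives
\[
 v(P_{y_{t+1}})-v(P_{y_t})\ge\frac{2-\delta-3\delta t}{100}\,nY
 \ge0.019(1+\delta)nY\ge19p\,v(E).
\]
Thus all the hypotheses of the lemma are satisfied.

The first family contributes $(n-D-1-f)Y$ to the sum in the lemma. The
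second contributes at least
\begin{align*}
 f\ell\sum_{t=51}^{98}\sum_{s=0}^{19p-1}(2000p-10tp-2s-1)
 &=19p^2f\ell\sum_{t=51}^{98}(1981-10t)\\
 &=1127232\,p^2f\ell\ \ge\ 1.1\,uY.
\end{align*}
Hence $(n-D-1-f+1.1\,u)Y\le(n+u+1)Y+O(1)$. For large $\ell$, this implies
$u/10\le2D+3$, against $u\ge1000D$.
\end{proof}

\section{A Thue--Siegel principle}
\label{sec:thue}

In this section we prove Theorem \ref{thm:thue}. The number $\xi$ plays
no role, and the implied constants depend only on $d$ and $\rho$. We
write $\cP(L,k)$ for the space of all $F\in\bQ[T,U]$ with $\deg_T(F)<L$
and $\deg_U(F)\le k$, and we put $F^{[i]}=(1/i!)\,\partial^iF/\partial
T^i$. We need two lemmas. The first is an interpolation result, obtained
through the usual Wronskian argument.

\begin{lemma}
 \label{lem:interp}
Let $\alpha$ be an algebraic number of degree $d$, let $K=\bQ(\alpha)$,
and let $k$, $L$, $M$ be positive integers with $k<d$ and
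$(k+1)L\ge d(M+k)$. Then the map from $\cP(L,k)$ to $K[T]/(T-\alpha)^M$
which sends $F$ to the class of $F(T,\alpha)$ is surjective.
\end{lemma}

\begin{proof}
Otherwise, some non-zero $\bQ$-linear form vanishes on the image. Such a
form can be written as
$G\mapsto\mathrm{Tr}_{K/\bQ}\,\mathrm{Res}_{T=\alpha}(G\psi)$, where
$\psi=\sum_{i=1}^Mc_i(T-\alpha)^{-i}$ is non-zero and has coefficients
$c_i\in K$. Define
\[
 \varphi_j=\sum_\sigma\sigma(\alpha)^j\psi^\sigma\qquad(0\le j\le k),
\]
where $\sigma$ runs through the complex embeddings of $K$. The value of
the linear form at $\alpha^jT^a$ is the sum of the finite residues of
$T^a\varphi_j$, that is the coefficient of $T^{-a-1}$ in the expansion of
$\varphi_j$ at infinity. It is zero for $0\le a<L$. So each $\varphi_j$
vanishes at infinity to order at least $L+1$.

For complex numbers $z_0,\dots,z_k$, the polar part of
$\sum_jz_j\varphi_j$ at $\sigma(\alpha)$ is
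$(\sum_jz_j\sigma(\alpha)^j)\psi^\sigma$. Since $k<d$, it follows that
$\varphi_0,\dots,\varphi_k$ are linearly independent, and so their
Wronskian $W$ is not zero. It vanishes at infinity to order at least
$(k+1)(L+1)$. For a given $\sigma$, replacing $\varphi_j$ by
$\varphi_j-\sigma(\alpha)^j\varphi_0$ for $j\ge1$ does not change $W$ and
makes these $k$ functions regular at $\sigma(\alpha)$. So $W$ has there a
pole of order at most $M+k$. As $W$ has no poles besides these $d$
points, we get $(k+1)(L+1)\le d(M+k)$, against the hypothesis.
\end{proof}

The second lemma is the relative Siegel lemma of Bombieri and Vaaler
\cite{BV} (see \cite[Theorem 2.9.19]{BG}). In its statement, $\mathcal H$
denotes the absolute multiplicative Weil height of a projective point.

\begin{lemma}
 \label{lem:siegel}
Let $K$ be a number field of degree $d$, and let $a_1,\dots,a_M$ be
non-zero points of $K^N$, with $dM<N$. There are $N-dM$ linearly
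independent points $x_\nu\in\bZ^N$, orthogonal to $a_1,\dots,a_M$, whose
maximum norms satisfy
$\prod_\nu\|x_\nu\|\le\prod_{i=1}^M(\sqrt N\,\mathcal H(a_i))^d$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:thue}]
Suppose that both inequalities hold. Define
\[
 k=\Big\lfloor\frac{d}{20f}\Big\rfloor,\quad
 m=\Big\lfloor\frac{\ell'}{\ell}\Big\rfloor,\quad
 L_0=\Big\lceil\frac{3dm}{k}\Big\rceil \et L=L_0+fm.
\]
The hypotheses give $d/(20f)\ge100$, and then
\begin{equation}
 \label{eq:param}
 \max\{f',b/\ell\}\le k/50,\quad k\le m,\quad m\ell\le\ell'\le2m\ell
 \et L+k\le4dm/k.
\end{equation}
Note that $m$ is not bounded in terms of $d$.

Let $\cV$ be the space of all $F\in\cP(L,k)$ such that
$F^{[i]}(\alpha,\alpha)=0$ for $0\le i<2m$. Since
$(k+1)L_0\ge d(2m+k)$, Lemma \ref{lem:interp} applies to $\cP(L_0,k)$
with $M=2m$. In particular, $\cV$ has dimension $(k+1)L-2md$. Each of the
$2m$ equations has coefficients of the form $\binom{a}{i}\alpha^{a-i+j}$
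with $a<L$ and $j\le k$, so its Weil height is at most $2^Le^{(L+k)b/d}$.
By Lemma \ref{lem:siegel}, the space $\cV$ has a basis $(F_\nu)$ of
polynomials with integer coefficients such that
\begin{equation}
 \label{eq:basis}
 \sum_\nu\log\|F_\nu\|\le2m(L+k)b+O(mL).
\end{equation}

Put $K'=\bQ(\beta,\beta')$ and $g=[K':\bQ]\le ff'$. We claim that the
$\bQ$-linear map
\[
 \theta\colon\cV\longrightarrow(K')^m,\qquad
 \theta(F)=\big(F^{[i]}(\beta,\beta')\big)_{0\le i<m}
\]
is surjective. Let $E$ be the minimal polynomial of $\beta$. The first
$m$ Taylor coefficients at $\beta$ identify the polynomials of $\bQ[T]$
of degree less than $fm$ with $\bQ(\beta)^m$. Moreover
$1,\beta',\dots,(\beta')^k$ span $K'$ over $\bQ(\beta)$, as $k\ge f'$. So
each point of $(K')^m$ is of the form
$(G_0^{[i]}(\beta,\beta'))_{0\le i<m}$ for some $G_0\in\cP(fm,k)$. We
have $E(\alpha)\neq0$ because $f<d$. Thus Lemma \ref{lem:interp} provides
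$G_1\in\cP(L_0,k)$ such that $G_0+E(T)^mG_1$ belongs to $\cV$. Its image
under $\theta$ is the given point, which proves the claim.

It follows that at least $gm$ of the polynomials $F_\nu$ lie outside the
kernel of $\theta$. Let $F$ be one of smallest norm among them. As each
term of the sum \eqref{eq:basis} is non-negative, we have
\begin{equation}
 \label{eq:F}
 g\log\|F\|\le2(L+k)b+O(L).
\end{equation}
Choose $i<m$ such that $G=F^{[i]}$ does not vanish at $(\beta,\beta')$.
The polynomial $G$ has integer coefficients, and the sum $\|G\|_1$ of
their absolute values is at most $e^{O(L)}\|F\|$. Since $G(T,\alpha)$
vanishes to order at least $m$ at $\alpha$, Taylor's formula gives
\begin{align*}
 |G(\beta,\beta')|
 &\le|G(\beta,\alpha)|+|G(\beta,\beta')-G(\beta,\alpha)|\\
 &\le e^{O(L)}\|F\|\big(|\beta-\alpha|^m+|\beta'-\alpha|\big)
 \le e^{O(L)}\|F\|\,e^{-dm\ell/2}.
\end{align*}
On the other hand, Liouville's inequality \cite[Proposition 3.14]{Wa}
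gives
\[
 \log|G(\beta,\beta')|\ge-(g-1)\log\|G\|_1
 -g\Big(\frac{L\ell}{f}+\frac{k\ell'}{f'}\Big).
\]
Combining these two estimates with \eqref{eq:F}, we obtain
\[
 dm\ell/2\le2(L+k)b+f'L\ell+fk\ell'+O(L).
\]
After division by $dm\ell$, this and \eqref{eq:param} yield
\[
 \frac12\le\frac{8b}{k\ell}+\frac{4f'}{k}+\frac{2fk}{d}
 +O\Big(\frac1\ell\Big)
 \le\frac{8}{50}+\frac{4}{50}+\frac1{10}+O\Big(\frac1\ell\Big),
\]
which is false when $\ell$ is sufficiently large.
\end{proof}

\section{The general upper bound}
\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}, part 1)]
Suppose that $\hw_n>2n-cn^{3/4}$. By \eqref{eq:choice}, the hypotheses of
\S\ref{sec:jump} are satisfied with $D\le10^{-7}n^{3/4}$. Take a large
jump, and let $E$ be the polynomial attached to it by Proposition
\ref{prop:jump}, of degree $f$ and height $\ell$. Let $i'$ be the jump
given by Proposition \ref{prop:next}. It tends to infinity with $\ell$,
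so Proposition \ref{prop:jump} attaches to it a polynomial $E'$, of
degree $f'$ and height $\ell'$. Put $d=\deg(Q_{i'})$ and $b=h_{i'}$. We
have $n-\Delta\le d\le n$, and so
\[
 ff'\le\frac{D^4}{n^2}\le\frac{d}{2000} \et
 \frac b\ell\le\frac{2000D}{f}\le\frac{d}{2000f}.
\]

By \eqref{eq:jumpE} and the choice of $i'$, we also have
$\ell'/f'\ge h_{i'+1}/D\ge500\,\ell/f$. In particular $E'\neq E$, and
Lemma \ref{lem:res} a) gives
\[
 (n-D)\min\{\ell,\ell'\}\le f\ell'+f'\ell+O(1)\le2f\ell'.
\]
Since $2f<n-D$, the minimum is $\ell$. Thus
$\ell'\ge(n-D)\ell/(2f)\ge d\ell/(20f)$.

Let $\alpha$, $\beta$ and $\beta'$ be the roots of $Q_{i'}$, $E$ and $E'$
provided by Lemma \ref{lem:root}. Using \eqref{eq:jumpQ},
\eqref{eq:jumpE} and $h_{i'+1}\ge\ell'\ge\ell$, we find
\begin{gather*}
 -\log|\xi-\alpha|\ge(n-D)\ell'-O(1),\\
 -\log|\xi-\beta|\ge(n-2D)\ell-O(1),\qquad
 -\log|\xi-\beta'|\ge(n-2D)\ell'-O(1).
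\end{gather*}
If the first jump is large enough, this gives $|\alpha|\le|\xi|+1$,
$|\alpha-\beta|\le e^{-d\ell/2}$ and $|\alpha-\beta'|\le e^{-d\ell'/2}$,
in contradiction with Theorem \ref{thm:thue}.
\end{proof}

The exponent $3/4$ enters this proof only through the condition
$ff'\le d/2000$ of Theorem \ref{thm:thue}. Everything else holds as long
as $D\le10^{-7}n$. To obtain $\hw_n\le(2-c)n$ for all $\xi$ and $n$, it
would therefore suffice to replace that condition by
$\max\{f,f'\}\le\epsilon d$ for some absolute constant $\epsilon>0$. We
do not know how to do this.

\end{document}
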